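\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Quot}{Quot}

\title{Representability of Moduli Stacks in Analytic Geometry over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The representability theorems of Porta--Yu and of Savage reduce the geometricity of a derived analytic stack to that of its truncation. Over $\mathbb{C}$, the basic truncated moduli problems are solved by theorems of Douady and Grauert. In this paper, we prove both theorems for Berkovich spaces over the Banach ring $\Z$. The Quot functor of any proper morphism is representable, and the moduli stack of all proper flat analytic spaces is geometric. No smoothness, projectivity or algebraicity is assumed. It follows that the stacks of coherent sheaves, vector bundles and line bundles on a proper flat family are geometric. We also show that proper spaces over non-archimedean fields with countable value group spread out to analytic families over $\Z$.
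\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Artin's theorem \cite{Art} constructs an atlas for an algebraic moduli problem. Its counterparts in derived analytic geometry, due to Porta and Yu \cite{PY} and, in a general relative setting, to Savage \cite{Sav}, begin one step later. They show that a nilcomplete stack with an obstruction theory is geometric \emph{provided that its truncation is geometric}. For moduli of proper spaces and of sheaves on them, this proviso contains the whole problem of convergence.

The geometry of Ben-Bassat, Kelly and Kremnizer \cite{BKK}, which motivates \cite{Sav}, is designed to work over a Banach ring. The universal case is $\Z$ with its usual absolute value, over which a connected space can have complex, $p$-adic and characteristic $p$ fibres. The aim of this paper is to solve the convergence problem over this base.

\subsection*{The Theorems of Douady and Grauert}

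Douady \cite{Dou66} proved that the compact subspaces of a complex space are parametrised by a complex space, and Pourcin \cite{Pou} proved the relative version. Grauert \cite{Gra} and Douady \cite{Dou74} extended Kuranishi's theorem by showing that every compact complex space has a versal deformation. Other proofs are due to Palamodov \cite{Pal} and to Forster and Knorr \cite{FK}.

Over a non-archimedean field, Conrad \cite{Con} constructed Quot spaces in the projective case, and Hartl and L\"utkebohmert \cite{HL} constructed Picard varieties of spaces with semistable reduction. Conrad and Gabber showed that proper rigid spaces spread out over noetherian formal schemes, see \cite[Section 13]{BMS}. More recently, Wang \cite{Wan} has studied analytic mapping stacks by means of GAGA, and Mikami \cite{Mik} has given a representability criterion for rigid analytic stacks.

\subsection*{Analytic Geometry over $\Z$}

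Analytic spaces over $\Z$ were defined by Berkovich \cite{Ber}, and their foundations are due to Poineau \cite{Poi10,Poi13} and to Lemanissier and Poineau \cite{LP}. Representability over $\Z$ does not follow from representability over each field. Every neighbourhood of the trivial absolute value contains archimedean points and almost all of the $p$-adic branches, so a single chart must converge at all of them. Formal models do not see the archimedean points. The usual Banach space argument fails too: the open mapping theorem gives an operator on one fibre, and its infinitely many entries need not extend to any common neighbourhood.

\subsection*{Representability Theorems over $\Z$}

In Section \ref{sec:spaces}, we recall the foundations and deal with the archimedean points, where the classical theorems apply. In Section \ref{sec:tame}, we introduce \emph{tame operators}. These are limits of banded matrices with finitely many distinct entries, and such matrices do spread out from a fibre. We show that division by a standard basis is tame. In Section \ref{sec:cech}, we prove the key linear statement: on a proper space, the identity of a \v{C}ech complex is \emph{tamely} homotopic to a compact operator. In Section \ref{sec:finite}, we deduce a finite dimensionality criterion for nonlinear equations. Sections \ref{sec:douady} and \ref{sec:grauert} contain the main results.

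\begin{introthm}[Theorem \ref{douady}]
Suppose that $X\to S$ is a proper morphism of analytic spaces over $\Z$ and that $E$ is a coherent sheaf on $X$. Then, $\Quot(E/X/S)$ is representable by an analytic space separated over $S$.
\end{introthm}

\begin{introthm}[Theorem \ref{grauert}]
The stack $\cM$ of proper flat morphisms of analytic spaces over $\Z$ is geometric. Moreover, every proper analytic space over a non-archimedean field with countable value group is a fibre of a proper flat morphism of analytic spaces over $\Z$.
\end{introthm}

Several ideas in the proofs are classical. Polydiscs on which a sheaf splits, and finite dimensionality through compactness, come from \cite{Dou66}. The division algorithm is that of Grauert, Hironaka and Galligo \cite{Gal}; see \cite{CVV} for Tate algebras. The description of a space by subspaces of products of polydiscs is as in \cite{Pal,FK}. Section \ref{sec:cech} follows the pattern of Tate's acyclicity theorem and of the finiteness theorems of Cartan--Serre and Kiehl. What is new is to carry out these arguments with operators that extend from a non-archimedean point to its neighbours over $\Z$.

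\subsection*{Applications}

For a proper flat family, we obtain spaces of morphisms and isomorphisms (Corollary \ref{hom}) and geometric stacks of coherent sheaves, vector bundles and line bundles (Corollary \ref{coh}). We also find that every proper analytic space over a field such as $\mathbb{C}((t))$ is a limit of compact complex spaces in a flat analytic family (Corollary \ref{limit}).

\subsection*{Connections with Derived Analytic Geometry}

Moduli of bundles and of complex structures are among the applications proposed in \cite{Sav}. Our results establish the geometricity of the corresponding classical stacks over $\Z$. We do not construct a representability context over $\Z$, and we make no claim about derived structures.

\section*{Notation}
\begin{itemize}
\item An \emph{analytic space} is an analytic space over $\Z$ in the sense of \cite{LP}. Spaces over a field are taken in the same sense, so they have no boundary. All valued fields are complete.
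\item $\cH(t)$ is the completed residue field of a point $t$. It has a countable dense subset. An \emph{$L$-fibre} over $t$ is the base change to a valued extension $L$ of $\cH(t)$.
\item For a compact rational subset $W\subset\A^m$, $\cB(W)$ is the completion, for the supremum norm, of the ring of rational functions without poles on $W$.
\item $D(r)$ and $\overline{D}(r)$ are the open and closed polydiscs of polyradius $r$.
\end{itemize}

\section{Analytic Spaces and Stacks}\label{sec:spaces}

\subsection{Analytic Spaces}

We use the following results, which hold over $\Z$ and over valued fields.

\begin{thm}[{\cite{Poi13}, \cite[Chapters 3, 4 and 8]{LP}}]\label{facts}\leavevmode
\begin{enumerate}
\item Fibre products exist, and morphisms to $\A^n$ are $n$-tuples of functions.
\item Local rings are noetherian, the structure sheaf is coherent, and any sum of coherent sheaves of ideals is coherent.
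\item If functions on a neighbourhood of $t\in\A^m$ converge uniformly to an analytic function, and their germs lie in an ideal of $\cO_t$, then so does the germ of the limit.
\item A coherent sheaf defined near $\{t\}\times\overline{D}(r)$ is generated by its sections on this set and has no higher cohomology there.
\item For $t\in\A^m$, the functions near $\{t\}\times\overline{D}(r)$ are the series $\sum a_\alpha x^\alpha$ with $a_\alpha\in\cB(W)$ and $\sum\|a_\alpha\|_W\,r'^\alpha<\infty$, for some neighbourhood $W$ of $t$ and some $r'>r$.
\end{enumerate}
\end{thm}

Statement (4) is proved in \cite{LP} for overconvergent affinoids, and follows for our sets by passing to the limit.

For a point $t$ of any analytic space $T$, let $R_t$ be the ring of functions near $\{t\}\times\overline{D}(r)$. For a valued field $L$, define $R_L$ in the same way. If $T$ is locally embedded in $\A^m$, then the elements of $R_t$ are the reductions of the series in (5). Applying (3) to partial sums and then using (4), we see that for any ideal $\mathfrak{a}\subset\cO_{T,t}$,
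\begin{equation}\label{coeff}
f\in\mathfrak{a}R_t\quad\Longleftrightarrow\quad\text{all coefficients of $f$ lie in $\mathfrak{a}$.}
\end{equation}

A \emph{chart} of a morphism $X\to S$ is an open set $U\subset X$ with a closed immersion $x:U\to S'\times D(\lambda)$, where $S'\subset S$ is open. Charts form a basis of the topology. Indeed, a set defined by inequalities $|P_k|<a_k$ and $|P'_k|>a'_k$, with the coordinates among the $P_k$, is embedded by the functions $P_k$ and $1/P'_k$. A morphism is \emph{proper} if it is separated and topologically proper. Flatness is defined on stalks.

We will also use the following form of the Hahn--Banach theorem. If $L_0\subset L_1$ are valued fields with countable dense subsets, then there are $L_0$-linear \emph{retractions} $L_1\to L_0$ of norm arbitrarily close to $1$. For an arbitrary extension of $L_0$, we apply this to the closed subfield generated by the countably many elements under consideration.

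\subsection{Geometric Stacks}

\begin{defn}
A morphism $P\to T$ is \emph{smooth} if $P$ is locally cut out, in an open subset of $\A^m_T$, by functions with linearly independent relative differentials. A stack in groupoids $\mathcal{X}$, for the topology of open covers, is \emph{geometric} if its diagonal is representable and there is a morphism from an analytic space to $\mathcal{X}$ whose base changes to analytic spaces are smooth and surjective.
\end{defn}

\begin{lem}\label{jacobian}
If $P\to T$ has the lifting property for square-zero extensions of germs of analytic spaces, then it is smooth.
\end{lem}

\begin{proof}
Let $J$ be the ideal of $P$ in an open subset of $\A^m_T$. Near any point there is a retraction $\pi:V(J^2)\to P$ over $T$. Put $\eta_j=x_j-\pi^*x_j\in J/J^2$. Taylor's formula gives $f=\sum_j(\partial f/\partial x_j)\eta_j$ for $f\in J/J^2$. Thus $d:J/J^2\to\cO_P^m$ is split injective, and minimal generators of $J$ have independent differentials.
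\end{proof}

\subsection{The Archimedean Branch}\label{arch}

The classical theorems which we need are as follows. For a proper morphism of complex spaces, the Quot functor of a coherent sheaf is represented by a separated complex space over the base \cite{Dou66,Pou}. Every compact complex space is a fibre of a proper flat family which is versal at every point \cite{Gra,Dou74,Bin}.

The archimedean absolute values $|\cdot|^\epsilon$, $0<\epsilon\leq1$, form an open subset of the spectrum of $\Z$. Over it, $\A^n$ is $\A^n_{\mathbb{R}}\times(0,1]$, with the structure sheaf pulled back from the first factor \cite[Chapter 3]{Poi10}. Hence spaces, morphisms and coherent sheaves over this branch are locally constant in $\epsilon$. If $X$ is proper over $S_1\times J$, with $S_1$ a space over $\mathbb{R}$ and $J$ an interval, then the segments $\{s\}\times J$ lift uniquely to $X$. So $X\simeq X_1\times J$, and likewise for coherent sheaves and morphisms. Finally, a Hausdorff space over $\mathbb{R}$ is the same as a Hausdorff complex space with an antiholomorphic involution.

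It follows that the Quot functor over this branch is represented by the complex Quot space with its involution, multiplied by an interval. Similarly, the complex versal families, multiplied by $(0,1]$, form an atlas for the archimedean part of the stack of proper flat spaces. The statements of Corollary \ref{flatcor} below reduce in the same way to standard facts about complex spaces. \emph{It therefore remains to work near non-archimedean points.} Their neighbourhoods may still contain archimedean points.

\section{Tame Operators and Division}\label{sec:tame}

\subsection{Tame Operators}

Each variable has a fixed radius, and each basis vector $e_k$ has a fixed positive weight. This assigns a size $|\mu|$ to each monomial $\mu=x^\alpha e_k$. Let $\Sigma$ be a set of monomials in finitely many variables and basis vectors. We write $R^\Sigma$ for the \emph{space of series} consisting of the overconvergent series supported on $\Sigma$, with coefficients in a valued field or in some $\cB(W)$.

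Let $N\geq1$ be an integer. We always work where $|2|^N<2$, which is an open set containing all non-archimedean points. There $|\cdot|^N$ satisfies the triangle inequality. Hence
\[
\Big\|\sum a_\mu\mu\Big\|:=\sum\big(|a_\mu|\,|\mu|\big)^N
\]
is subadditive and submultiplicative, where over $\cB(W)$ we read $|a_\mu|$ as $\|a_\mu\|_W$. The norm of a matrix $P$ is $\sup_\mu\|P\mu\|/\|\mu\|$. Over a non-archimedean field, $\|f\|^{1/N}$ decreases to the \emph{maximum norm} $\max|a_\mu||\mu|$ as $N\to\infty$.

\begin{defn}
Consider matrices between two spaces of series, written in a common set of variables.
\begin{enumerate}
\item A matrix is \emph{banded} if it has finitely many distinct entries, and only finitely many vectors $\beta-\alpha$ occur for its non-zero entries from $x^\alpha e_k$ to $x^\beta e_l$.
\item It is \emph{tame} if, for some $N$, it is a limit in norm of banded matrices, uniformly for polyradii near the given one.
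\item It is \emph{compact} if it is such a limit of matrices with finitely many non-zero entries.
\item A \emph{parametrix} of a tame operator $D$ is a tame operator $\Pi$ such that $\Pi D-1$ is compact.
\end{enumerate}
\end{defn}

Tame operators preserve overconvergence and form an additive category, in which the compact operators form an ideal. Multiplication by a series and projection to a set of monomials are tame. Substitution of variables of smaller radii is compact. Over a non-archimedean field, $N$ may always be increased. In each construction we fix one $N$ which works for the finitely many operators involved.

\begin{lem}\label{continuity}
Suppose that $P$ is a series or a tame operator over $\cB(W)$, and that $t$ is an interior point of $W$. As $W'$ shrinks to $t$ and $r'\to r$, the norm of $P$ over $W'$ at polyradius $r'$ tends to the norm of $P(t)$ at $r$. In particular, an operator with $\|P(t)-1\|<1$ has a tame inverse near $t$.
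\end{lem}

\begin{proof}
For series, use dominated convergence. A banded matrix has finitely many columns up to translation. So its norm is a continuous function of the polyradius and of the norms of finitely many elements of $\cB(W)$. The general case follows by uniform approximation, and the last statement from the geometric series.
\end{proof}

Over a germ $(T,t)$, we apply these notions to lifts to an ambient affine space. The resulting operators are linear over the functions on that space, so they descend to $R_t$.

\subsection{Standard Bases}

A \emph{shape} consists of monomials $m_1,\dots,m_p$ of $R^k$, together with a partition of the set of their multiples into sets $m_a\Sigma_a$. Let $\Delta$ be the set of remaining monomials. Let $R$ be $R_t$ or $R_L$, and suppose that
\begin{equation}\label{small}
g_a=m_a+v_a,\qquad \|v_a\|<\|m_a\|,
\end{equation}
where for $R_t$ the norm is that of the value at $t$. Consider the map
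\begin{equation}\label{division}
\bigoplus_a R^{\Sigma_a}\oplus R^\Delta\longrightarrow R^k,\qquad (q,w)\longmapsto\sum_a q_ag_a+w.
\end{equation}
For $v=0$ it is a banded isomorphism. In general it is this isomorphism followed by $1+\epsilon$, where $\epsilon$ is tame of norm at most $\max_a\|v_a\|/\|m_a\|<1$. So it has a tame inverse. We denote the last component of the inverse by $\rem_g$. Each step of the division is norm non-increasing, so $\|\rem_g\|\leq1$.

\begin{defn}
A submodule $Q\subset R^k$ is \emph{adapted} to the shape if it contains elements $g_a$ as in \eqref{small} and $Q\cap R^\Delta=0$.
\end{defn}

In this case $R^k=Q\oplus R^\Delta$ and the $g_a$ generate $Q$. There is a unique choice with $v_a\in R^\Delta$, namely $m_a-\rem_g(m_a)$. We call it the \emph{standard basis}.

A finite family of radii and weights is \emph{generic} for a non-archimedean field $L$ if it is multiplicatively independent modulo $|L^\times|$. If $|L^\times|$ is countable, then generic families are dense and can always be enlarged. We always choose weights generically.

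\begin{lem}\label{generic}
If the radii are generic for $L$, then every submodule $Q\subset R_L^k$ is adapted to some shape for all large $N$. In particular, it is finitely generated and closed.
\end{lem}

\begin{proof}
A non-zero series has a unique largest term. By Dickson's lemma, the leading monomials of the elements of $Q$ are the multiples of finitely many monomials $m_a$. Choose $g_a\in Q$ with leading term $m_a$. Then \eqref{small} holds for large $N$, and no non-zero element of $Q$ is supported on $\Delta$. Finally, $Q=\ker(\rem_g)$.
\end{proof}

\subsection{Flat Families}

Let $F$ be a coherent quotient of $\cO^k$ near $K=\{t\}\times\overline{D}(r)$, where $t\in T$ may be archimedean. Let $Q\subset R_t^k$ be the kernel on sections. For an extension $L$ of $\cH(t)$, let $Q_L\subset R_L^k$ be the kernel for the $L$-fibre of $F$. It is generated by the image of $Q$. Fix a shape and an exponent $N$.

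\begin{prop}\label{flat}\leavevmode
\begin{enumerate}
\item Elements $g_a$ as in \eqref{small} generate an adapted module if and only if
\begin{equation}\label{buchberger}
\rem_g(x^\beta g_a)=0\quad\text{for all $\beta$ and $a$.}
\end{equation}
These equations define a closed subspace of a neighbourhood of $t$.
\item If $Q$ is adapted, then it remains so at nearby points and after any base change.
\item $Q$ is adapted if and only if $Q_L$ is adapted and $F$ is flat over $T$ along $K$.
\end{enumerate}
\end{prop}

\begin{proof}
The equations \eqref{buchberger} are clearly necessary. By continuity and Theorem \ref{facts}(3), they imply that $\rem_g$ vanishes on the module generated by the $g_a$, so they are sufficient. All coefficients in \eqref{buchberger} are defined on one neighbourhood of $t$, so they generate a coherent ideal by Theorem \ref{facts}(2). This proves (1), and (2) follows.

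Suppose that $Q$ is adapted, so that $F(K)=R_t^\Delta$. By \eqref{coeff}, this module $M$ satisfies $(\mathfrak{a}M:a)=(\mathfrak{a}:a)M$ for all ideals $\mathfrak{a}$ and elements $a$ of $\cO_{T,t}$. Induction on the number of generators of $\mathfrak{a}$ gives $\operatorname{Tor}_1(\cO_{T,t}/\mathfrak{a},M)=0$, so $M$ is flat. By Theorem \ref{facts}(4), flatness of $F(K)$ is equivalent to flatness of $F$ along $K$.

Conversely, suppose that $F$ is flat along $K$ and $Q_L$ is adapted. Applying a retraction to the coefficients of the standard basis shows that $Q_{\cH(t)}$ is adapted. The image of $Q$ is dense in $Q_{\cH(t)}$, so $Q$ contains elements satisfying \eqref{small}. Put $Q'=Q\cap R_t^\Delta$. By division, $R^\Delta_t/Q'=F(K)$. The elements of $Q'$ vanish in the fibre, so $Q'\subset\mathfrak{m}_tR_t^\Delta$ by \eqref{coeff}. Flatness gives $Q'=\mathfrak{m}_tQ'$. Hence all coefficients of elements of $Q'$ lie in $\bigcap_n\mathfrak{m}_t^n=0$.
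\end{proof}

We deduce the fibrewise criteria that we need. See \cite{Bgr} for a general study of such criteria.

\begin{cor}\label{flatcor}
Let $X$ and $Y$ be spaces over $T$, and let $t\in T$.
\begin{enumerate}
\item Flatness of a coherent sheaf over $T$ is stable under base change.
\item A surjection of $T$-flat coherent sheaves on $X$ which is an isomorphism on an $L$-fibre over $t$ is an isomorphism near $X_t$.
\item Suppose that $X$ and $Y$ are flat over $T$, and that $p:X\to Y$ is an open immersion on an $L$-fibre over $t$. Then, $p$ is injective on $X_t$ and is a local isomorphism at each of its points.
\item If $X$ is proper over $T$ and $G\to F$ is a map of coherent sheaves with $F$ flat over $T$, then the vanishing of this map is represented by a closed subspace of $T$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $t$ is non-archimedean. Every point of $X_t$ lies inside a closed polydisc of generic polyradius in some chart. By Lemma \ref{generic} and Proposition \ref{flat}, a flat sheaf has an adapted presentation there. This gives (1). In (2), the two kernels are adapted to the same shape and one contains the other, so they are equal. For (4), cover $X_t$ by the interiors of finitely many such polydiscs, and set equal to zero the remainders of the images of generators of $G$.

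For (3), let $x\in X_t$ and $y=p(x)$. The fibre $p^{-1}(y)$ becomes a single reduced rational point after a field extension, which gives injectivity. Choose a chart of the morphism $p$ around $x$, with coordinates $w_j$, and radii $r_j>|w_j(x)|$. The ideal of the fibre is adapted with $m_j=w_j$ and $\Delta=\{1\}$. By retraction and density, as above, the ideal of $X$ over $\cO_{Y,y}$ contains elements satisfying \eqref{small}. By division it contains elements $w_j-\varphi_j$ with $\varphi_j\in\cO_{Y,y}$. So $p$ is a closed immersion near $x$, and we conclude by (2).
\end{proof}

\section{Tame \v{C}ech Complexes}\label{sec:cech}

In this section, $L$ is a non-archimedean field with countable value group, $Y$ is a proper space over $L$, and $F$ is a coherent sheaf on $Y$. All radii which occur together are chosen to form a generic family.

\subsection{Boxes}

By Lemma \ref{generic}, a presentation identifies a finite $R_L$-module with a space of series $R_L^\Delta$.

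\begin{lem}\label{exact}
Linear maps of finite $R_L$-modules are tame. In particular, the tame structure does not depend on the presentation. Short exact sequences of such modules are split by tame maps.
\end{lem}

\begin{proof}
A linear map is given by a matrix of series followed by a remainder. Given an exact sequence $0\to M'\to M\to M''\to0$, present $M''$ by a composite $R^k_L\to M\to M''$, whose kernel has standard basis $g$. Then \eqref{division} decomposes each element of $M$ tamely as $\sum q_a[g_a]+[w]$. The first term lies in $M'$, and $w\mapsto[w]$ is a section of $M\to M''$.
\end{proof}

\begin{defn}
A \emph{box} $b=(U,x,r)$ is a chart $x:U\to D(\lambda)$ of $Y$ with a polyradius $r<\lambda$. Put $K_b=\{|x|\leq r\}$ and $K_b^\circ=\{|x|<r\}$. Let $F(b)$ be the module of sections near $K_b$, with its tame structure. The \emph{product} of two boxes is $bb'=(U\cap U',(x,x'),(r,r'))$.
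\end{defn}

The product is a box because $Y$ is separated.

\begin{lem}\label{redundant}
The restriction $F(b)\to F(bb')$ is tame. If $K_b\subset K_{b'}^\circ$, then it has a tame inverse.
\end{lem}

\begin{proof}
Present both modules by the same generators. The restriction is then an inclusion of series followed by a remainder. If $K_b\subset K^\circ_{b'}$, then $K_{bb'}=K_b$. Apply the spectral radius formula on a slightly larger affinoid $\{|x|\leq r^+\}$. It shows that each $x'^\gamma$ is represented by a series $h_\gamma(x)$ of maximum norm at most $C(\theta r')^\gamma$ at $r^+$, for some $\theta<1$. The inverse is induced by $\sum f_\gamma(x)x'^\gamma\mapsto\sum f_\gamma h_\gamma$. This is a sum of tame operators which converges uniformly for nearby polyradii.
\end{proof}

\subsection{Acyclicity and Finiteness}

For boxes $c_1,\dots,c_l$ and a set of indices $J$, write $c_J=\prod_{j\in J}c_j$.

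\begin{prop}\label{tate}
If $K_b\subset\bigcup_jK_{c_j}^\circ$, then the augmented alternating \v{C}ech complex
\[
\mathcal{C}(b):\qquad 0\to F(b)\to\bigoplus_{|J|=1}F(bc_J)\to\bigoplus_{|J|=2}F(bc_J)\to\cdots
\]
has a tame contraction.
\end{prop}

\begin{proof}
If $K_b$ lies in a single $K^\circ_{c_j}$, then $\mathcal{C}(b)$ is the cone of a tame isomorphism by Lemma \ref{redundant}. We reduce to this case.

Let $f$ be a polynomial in the coordinates of $b$, and let $\sigma\sigma'>1$. Form $b_+$ by adjoining to $b$ the coordinate $T=f$ with radius $\sigma$. Form $b_-$ by adjoining $T'=1/f$ with radius $\sigma'$, and $b_\pm$ by adjoining both. Put $M=F(b)$, and write $M\langle T\rangle$ for the module of overconvergent series over $M$. Since $TT'$ is the leading term of $TT'-1$, we have a tame isomorphism
\[
M\langle T,T^{-1}\rangle:=M\langle T,T'\rangle/(TT'-1)\simeq M\langle T\rangle\oplus T'M\langle T'\rangle.
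\]
So both of the following complexes are tamely contractible:
\[
\begin{array}{ccccc}
0&\to&M\langle T\rangle\oplus T'M\langle T'\rangle&\to&M\langle T,T^{-1}\rangle,\\[2pt]
M&\to&M\langle T\rangle\oplus M\langle T'\rangle&\to&M\langle T,T^{-1}\rangle.
\end{array}
\]
Multiplication by $T-f$ maps the first to the second, sending $T'h$ to $(1-fT')h$. It is injective, because $T-f$ and $1-fT'$ define graphs over open subsets of $Y$ and so are non-zero-divisors on the pullback of $F$. It is tamely split in each degree by Lemma \ref{exact}. Hence its cokernel
\[
0\to F(b)\to F(b_+)\oplus F(b_-)\to F(b_\pm)\to0
\]
is tamely split exact. Applying this to each $bc_J$ gives a degreewise split exact sequence
\[
0\to\mathcal{C}(b)\to\mathcal{C}(b_+)\oplus\mathcal{C}(b_-)\to\mathcal{C}(b_\pm)\to0.
\]
So the proposition holds for $b$ if it holds for $b_+$, $b_-$ and $b_\pm$.

The set $K_b$ is compact and its topology is generated by the functions $|f|$. Hence, after finitely many subdivisions of this kind, with $\sigma\sigma'$ close to $1$, each piece lies in some $K^\circ_{c_j}$.
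\end{proof}

\begin{defn}
Finitely many boxes $b_i=(U_i,x_i,r_i)$ form a \emph{good cover} if there are $r_i^-<r_i$ such that the sets $\{|x_i|<r_i^-\}$ cover $Y$.
\end{defn}

By compactness, any finite cover by charts gives a good cover.

\begin{thm}\label{cartanserre}
For a good cover, the identity of the \v{C}ech complex $C(b)=\bigoplus_{I\neq\emptyset}F(b_I)$ is tamely homotopic to a compact operator.
\end{thm}

\begin{proof}
Let $c_i=(U_i,x_i,r_i^-)$, written in new variables. Let $C(b,c)$ be the total complex of the double complex $F(b_Ic_J)$, where $I,J\neq\emptyset$. By Proposition \ref{tate}, the augmentation $C(b)\to C(b,c)$ is a tame homotopy equivalence.

The usual \v{C}ech homotopy connects this augmentation to the composite $C(b)\to C(c)\to C(b,c)$. Its components are, up to sign, the restrictions $F(b_{I\cup J})\to F(b_Ic_J)$. These are tame, because $F(b_Ic_J)\to F(b_{I\cup J}c_J)$ is a tame isomorphism by Lemma \ref{redundant}. Finally, $C(b)\to C(c)$ is compact, since it decreases all radii.
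\end{proof}

\subsection{Diagram Chasing}\label{chase}

Let $D:E\to E'$ be a tame operator. Writing $\Hom$ for tame operators, put
\[
\Phi(M)=\Hom(E,M)\big/\big(\{\text{compact operators}\}+\Hom(E',M)\circ D\big).
\]
This is an additive functor which kills compact operators. So it preserves exact sequences of finite modules by Lemma \ref{exact}. By Theorem \ref{cartanserre}, it takes the \v{C}ech complex of a good cover to a complex which is exact in \emph{every} degree, including degree $0$.

The class of the identity in $\Phi(E)$ is killed by $\Phi(D)$, and it vanishes exactly when $D$ has a parametrix. Therefore, \emph{to construct a parametrix it suffices to show that $\Phi(D)$ is injective}. In such arguments we omit $\Phi$ from the notation.

\section{Finite Dimensionality}\label{sec:finite}

\subsection{Spaces of Solutions}

Let $S$ be a closed subspace of an open set $V\subset\A^m$, and let $s\in S$ be non-archimedean. Let $\Theta:E\to E'$ be a map of spaces of series. We assume that each component of $\Theta(z)$ is either a polynomial in the components of $z$, whose coefficients are series over $V$, or a banded linear function of $z$ over $V$. Let $\operatorname{Sol}(\Theta)$ send $T\to S$ to the set of overconvergent solutions of $\Theta(z)=0$ over $T$.

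\begin{thm}\label{elimination}
Suppose that $z_0$ is a solution over a valued extension $L$ of $\cH(s)$, and that the derivative $D=D\Theta(z_0)$ has a parametrix. Then, $\operatorname{Sol}(\Theta)$ has an open subfunctor which is represented by an analytic space and has $z_0$ as an $L$-point.
\end{thm}

\begin{proof}
Let $\kappa\subset L$ be the field generated by the image of $\cO_{V,s}$ and the coefficients of $z_0$. The entries of $D$ lie in its closure. Apply a retraction onto this closure to the entries of a parametrix, and then approximate. We obtain a banded matrix $\Pi$ over $\kappa$, and a matrix $K$ with finitely many non-zero entries, such that $\|\Pi D-1-K\|<1/8$.

Let $H$ be a finite set of monomials of $E$, and let $\tau$ be the projection away from $H$. Write $z=(u,y)$, with $u\in\A^H$ and $y=\tau z$. Let $w_0\in V\times\A^H$ be the point given by $s$ and the $H$-part of $z_0$. If $H$ is large, then $\tau K=0$, and the finitely many distinct entries of $\Pi$ are values of functions near $w_0$. So $\Pi$ extends to a neighbourhood of $w_0$. Expand in powers of $y$:
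\[
\Psi(u,y):=y-\tau\Pi\Theta(u,y)=c(u)+M(u)y+\Psi_{\geq2}(u,y).
\]
On the ball $\|y\|\leq\delta\leq1$, the last term has Lipschitz constant at most $C\delta$. Here $C$ depends only on bounds for $\|u\|$, $\|\Pi\|$ and the coefficients of $\Theta$, and hence can be chosen independently of $H$. Fix $\delta$ with $C\delta<1/4$. As $H$ grows, the $H$-part of $z_0$ tends to $z_0$. So for large $H$ we have, at $w_0$,
\[
\|c\|<\delta/2,\qquad\|M\|<1/4,\qquad\|\tau z_0\|<\delta.
\]
By Lemma \ref{continuity}, the estimates for $c$, $M$ and $\Psi_{\geq2}$ hold over $\cB(W)$ for some neighbourhood $W$ of $w_0$, and for all nearby polyradii. Thus $\Psi$ is a contraction of the ball of radius $\delta$. Its fixed point $\sigma$ is an overconvergent series over $\cB(W)$ with $\|\sigma\|<\delta$.

Consider the open subfunctor of solutions $(u,y)$ over $T$ such that $T$ maps to the interior of $W$ and $\|y(t)\|<\delta$ for all $t\in T$. We claim that $y=\sigma(u)$ on it. Near $t$, lift all the data to an ambient affine space of $T$. After shrinking, the lift $\tilde{y}$ has norm less than $\delta$. Its iterates under $\Psi$ converge to the pullback of $\sigma$, and they all reduce to $y$ on $T$. The claim follows from Theorem \ref{facts}(3). The same contraction argument applies to $z_0$.

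The subfunctor is therefore the subspace of the interior of $W$ defined by the ideal of $S$ and the coefficients of $\Theta(u,\sigma(u))$. This is an analytic space by Theorem \ref{facts}(2).
\end{proof}

\subsection{Equations for Standard Bases}\label{equations}

We apply this theorem to the following kind of system. Fix a shape, and take as unknowns the elements $v_a\in R^\Delta$, with $g_a=m_a+v_a$. To \emph{impose} an element $f\in R^k$, which may depend linearly on the unknowns, means to add new unknowns $q_{f,a}\in R^{\Sigma_a}$ and the equation
\begin{equation}\label{impose}
f=\sum_aq_{f,a}\,g_a.
\end{equation}
By \eqref{division}, the $q_{f,a}$ are determined by the other unknowns.

Suppose that a solution over $L$ is the standard basis of $Q$, for generic radii, and put $M=R_L^k/Q$. Denote tangent vectors by dots. By \eqref{division}, the linearisation of \eqref{impose} expresses $\dot{q}$ tamely in terms of the other variables, and imposes the relation
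\begin{equation}\label{linear}
\dot{f}=\sum_aq_{f,a}\,\dot{v}_a\quad\text{in }M.
\end{equation}

We always impose the elements $x^\beta g_a$ with $|\beta|\leq d$, for a large $d$. Each of them gives a syzygy among the $g_a$. As $\beta$ ranges over all exponents, these syzygies span a dense subspace of the module of syzygies. Indeed, they are the images of the monomials under the continuous projection $w\mapsto w-q(\sum w_ag_a)$ onto that module, where $q(-)$ denotes the quotient in \eqref{division}. By Lemma \ref{generic}, they generate it once $d$ is large. The corresponding relations \eqref{linear} then say exactly that
\begin{equation}\label{tangent}
\dot{v}\in\Hom_{R_L}(Q,M)\subset M^p.
\end{equation}

\section{The Douady Space}\label{sec:douady}

\subsection{The Quot Functor}

Let $X\to S$ be proper, and let $E$ be a coherent sheaf on $X$. The functor $\Quot(E/X/S)$ sends $T\to S$ to the set of coherent quotients of $E_T$ which are flat over $T$. It is well defined by Corollary \ref{flatcor}(1).

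\begin{thm}\label{douady}
The functor $\Quot(E/X/S)$ is represented by an analytic space separated over $S$. If $L$ is a non-archimedean field with countable value group, then every coherent quotient of $E$ on an $L$-fibre comes from an $L$-point of this space.
\end{thm}

\begin{proof}
Let $F_0$ be such a quotient on the $L$-fibre over $s\in S$. By Section \ref{arch}, it suffices to construct a representable open subfunctor containing $F_0$. These subfunctors then glue, and separatedness follows from Corollary \ref{flatcor}(4).

\emph{The equations.} After shrinking $S$, choose charts $x_i:U_i\to S\times D(\lambda_i)$ and radii $r_i^-<r_i<\lambda_i$, generic for $L$, such that the sets $\{|x_i|<r_i^-\}$ cover $X$. They give a good cover $(b_i)$ of the $L$-fibre. Choose surjections $\cO^{k_i}\to E$ near the closed polydiscs of polyradius $r_i$. For $I=\{i\}$ or $I=\{i,j\}$, put $k_I=\sum_{i\in I}k_i$. We obtain a surjection $\cO^{k_I}\to E$ near the product of the closed polydiscs. Shrinking $S$ again, choose finitely many generators of its kernel.

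Choose shapes and $N$ so that the kernels $Q_I$ of $R_L^{k_I}\to F_0(b_I)$ are adapted. Take unknowns $g_I$ for these shapes, and impose on $g_I$:
\begin{enumerate}
\item the elements $x^\beta g_{I,a}$ with $|\beta|\leq d$;
\item the chosen generators of the kernel of $\cO^{k_I}\to E$;
\item when $I=\{i,j\}$, the elements $g_{i,a}$ and $g_{j,a}$.
\end{enumerate}
Call this system $\Theta$, and let $z_0$ be the solution given by $F_0$.

\emph{The parametrix.} Let $G=\mathcal{H}om(\ker(E_L\to F_0),F_0)$. We argue as in Section \ref{chase}. Suppose that $(\dot{v},\dot{q})$ is killed by $D\Theta(z_0)$. By \eqref{linear} and \eqref{tangent}, equations (1) and (2) say that $\dot{v}_I\in G(b_I)$. Equations (3) say that $\dot{v}_{ij}$ agrees with the restriction of $\dot{v}_i$ on the $g_{i,a}$. These generate $\ker(E_L\to F_0)$, so $\dot{v}_{ij}$ is the restriction of $\dot{v}_i$, and likewise of $\dot{v}_j$. Thus $(\dot{v}_i)$ is a \v{C}ech $0$-cocycle of $G$, and so it vanishes. Then $\dot{v}_{ij}$ and $\dot{q}$ vanish too. Hence $D\Theta(z_0)$ has a parametrix.

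Let $Z$ be the space given by Theorem \ref{elimination}, and let $z\in Z$ be the image of $z_0$. After shrinking $Z$, let $Z'\subset Z$ be the closed subspace on which all the equations \eqref{buchberger} hold. It contains $z_0$.

\emph{The universal family.} Let $\mathcal{Q}$ be the subfunctor of quotients whose fibres lie over $|2|^N<2$ and are adapted to the chosen shapes. It is open by Proposition \ref{flat}. Taking standard bases gives a map $\nu:\mathcal{Q}\to\operatorname{Sol}(\Theta)$. This is a monomorphism because the polydiscs cover $X$, and it sends $\nu^{-1}(Z)$ into $Z'$.

Conversely, near $z\in Z'$, the $g_I$ define flat quotients $F_I$ of $E$ on polydiscs of polyradius slightly larger than $r$. This follows from (2) and Proposition \ref{flat}. By (3), there are surjections $F_i\to F_{ij}$ on the overlaps. They are isomorphisms on the $L$-fibre. By Corollary \ref{flatcor}(2) and compactness, they are isomorphisms over a neighbourhood $Z''$ of $z$ in $Z'$, on polydiscs still slightly larger than the original ones. So the $F_i$ glue to a flat quotient of $E_{Z''}$ with standard bases $g_I$.

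The monomorphism $\nu^{-1}(Z'')\to Z''$ therefore has a section, so it is an isomorphism.
\end{proof}

\subsection{Spaces of Morphisms}

\begin{cor}\label{hom}
If $X$ and $Y$ are proper and flat over $S$, then $\Hom_S(X,Y)$ and $\Isom_S(X,Y)$ are representable. For $L$ as in Theorem \ref{douady}, every isomorphism of $L$-fibres comes from an $L$-point of $\Isom_S(X,Y)$.
\end{cor}

\begin{proof}
A morphism of proper flat spaces which is an isomorphism on an $L$-fibre is an isomorphism over a neighbourhood, by Corollary \ref{flatcor}(3) and properness. Hence taking graphs identifies both functors with open subfunctors of $\Quot(\cO/X\times_SY/S)$.
\end{proof}

\section{The Moduli Stack of Proper Spaces}\label{sec:grauert}

Let $\cM(T)$ be the groupoid of proper flat morphisms $Y\to T$. The stack $\cM$ has representable diagonal by Corollary \ref{hom}. Fix a non-archimedean field $L$ with countable value group and a proper space $Y_0$ over $L$. We will construct a smooth morphism to $\cM$ whose image contains $Y_0$.

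\subsection{The Linearised Problem}

Choose a good cover $(b_i)$ of $Y_0$, where $b_i$ has $n_i$ coordinates. For $1\leq|I|\leq3$, let $Q_I$ be the ideal of $Y_0$ in the polydisc of $b_I$, and choose a shape to which it is adapted. Take unknowns $g_{I,a}=m_{I,a}+v_{I,a}$. Impose on $g_I$ the elements $x^\beta g_{I,a}$ with $|\beta|\leq d$, and the elements $g_{I',a}$ with $I'\subsetneq I$. Call this system $\Theta$. Let $z_0$ be the solution given by $Y_0$, and put $D=D\Theta(z_0)$.

Let $C^1$ be the space of the unknowns $v$, and let $C^0=\bigoplus_i(R^{\Delta_i})^{n_i}$. Over $L$ we have $C^0=\bigoplus_i\cO(b_i)^{n_i}$, the space of infinitesimal changes of coordinates. Define a tame operator
\[
\delta_g:C^0\to C^1,\qquad(\delta_g\xi)_{I,a}=\rem_{g_I}\Big(\sum_{i\in I}\frac{\partial g_{I,a}}{\partial x_i}\cdot\xi_i\Big).
\]
Write $\delta$ for its value at $z_0$.

\begin{prop}\label{slice}
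There are a banded matrix $h:C^1\to C^0$ over $L$ and a matrix $K$ with finitely many non-zero entries such that $\|h\delta-1-K\|<1/4$. For any such $h$, the operator $(\dot{v},\dot{q})\mapsto(D(\dot{v},\dot{q}),h\dot{v})$ has a parametrix.
\end{prop}

\begin{proof}
Let $\cN_I$ be the normal sheaf of the chart of $b_I$, and put $n_I=\sum_{i\in I}n_i$. There is an exact sequence
\begin{equation}\label{tangentsheaves}
0\to\cT^0\to\cO^{n_I}\to\cN_I\to\cT^1\to0.
\end{equation}
The tangent sheaves $\cT^0$ and $\cT^1$ are coherent sheaves on $Y_0$ which do not depend on the chart. Indeed, locally, an additional coordinate adds a summand $\cO\xrightarrow{\sim}\cO$ to the two middle terms. For $I'\subset I$, the projection induces a map of these sequences which is the identity on $\cT^0$ and $\cT^1$. We now make two chases as in Section \ref{chase}.

First, suppose that $\delta\xi=0$. By \eqref{tangentsheaves} for $|I|\leq2$, the $\xi_i$ form a $0$-cocycle of $\cT^0$. So $\xi=0$, and $\delta$ has a parametrix. Approximating it gives $h$. Note that $h\delta$ is invertible modulo compact operators.

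Second, suppose that $D(\dot{v},\dot{q})=0$ and $h\dot{v}=0$. By \eqref{linear} and \eqref{tangent}, we have $\dot{v}_I\in\cN_I(b_I)$, and $\dot{v}_I$ maps to the restriction of $\dot{v}_{I'}$ for $I'\subset I$. The classes of the $\dot{v}_i$ form a $0$-cocycle of $\cT^1$, so they vanish. Hence there is $\xi$ such that $w=\dot{v}-\delta\xi$ has $w_i=0$ for all $i$.

Each $w_I$ then has zero class in $\cT^1$, so it is the image of some $(\theta_{I,i})_{i\in I}\in\cO(b_I)^{n_I}$. Since $w_i=0$, we have $\theta_{I,i}\in\cT^0(b_I)$. These elements are unique up to adding the same element of $\cT^0(b_I)$ to all of them. Compatibility with the $w_I$ for $|I|=3$ shows that $\theta_{ij,j}-\theta_{ij,i}$ is a $1$-cocycle of $\cT^0$. It is therefore a coboundary $\theta_j-\theta_i$, and then $w=\delta\theta$.

Thus $\dot{v}=\delta(\xi+\theta)$. Since $h\dot{v}=0$, we get $\xi+\theta=0$. Hence $\dot{v}=0$ and $\dot{q}=0$.
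\end{proof}

Let $\tau$ be the projection of $C^0$ away from a finite set of monomials, large enough that $\tau K=0$.

\begin{lem}\label{gauge}
After enlarging this finite set and changing the coordinates $x_i$ on $Y_0$, we may assume that
\begin{enumerate}
\item $z_0$ satisfies $\tau hv=0$;
\item the derivative of the system $(\Theta,\tau hv)$ at $z_0$ has a parametrix;
\item $\|\tau h\delta-1\|<1/2$ on $\tau C^0$.
\end{enumerate}
\end{lem}

\begin{proof}
Statements (2) and (3) hold for the original coordinates, since $h-\tau h$ is compact. They persist under perturbations of $z_0$ which are small at a slightly larger polyradius, and the permitted size does not depend on $\tau$. So it suffices to achieve (1) by a perturbation which tends to zero as the finite set grows.

We work over $L$ with the maximum norm $|\cdot|$ at a fixed $r'$ slightly larger than $r$. For small $\xi\in\tau C^0$, the maps $a_\xi:x_i\mapsto x_i+\xi_i(x_i)$ are automorphisms of the polydiscs, compatible with the projections. Substitution of $a_\xi$ preserves leading terms at $r$. So the ideals of $Y_0$ in the coordinates $a_\xi^{-1}\circ x$, which are generated by the $g_{I,a}\circ a_\xi$, are adapted to the same shapes. Let $m+v(\xi)$ be their standard bases.

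Since $L$ is non-archimedean, the divided derivatives $\partial^\gamma/\gamma!$ have norm at most $r'^{-\gamma}$. Taylor's formula and the geometric series for \eqref{division} therefore give
\[
v(\xi)=v+\delta\xi+v_{\geq2}(\xi),
\]
where $v_{\geq2}$ has Lipschitz constant $O(\epsilon)$ on the ball $|\xi|\leq\epsilon$. By Proposition \ref{slice}, the maximum norm of $\tau h\delta-1$ on $\tau C^0$ is bounded by a constant less than $1$, independently of $\tau$. Hence $\xi\mapsto\xi-\tau hv(\xi)$ is a contraction of a fixed small ball once $|\tau hv|$ is small enough. Its fixed point satisfies $\tau hv(\xi)=0$ and $|\xi|\leq|\tau hv|$. Finally, $|\tau hv|$ tends to zero as the finite set grows.
\end{proof}

\subsection{The Versal Family}

Let $V$ be an affine space with one coordinate for each distinct non-zero entry of $h$. Then $h$ extends to a banded matrix over $V$, and its entries define an $L$-point of $V$. Apply Theorem \ref{elimination} to the system $(\Theta,\tau hv)$ over $V$. In the resulting space, near $z_0$, let $U$ be the closed subspace defined by all the equations \eqref{buchberger}. Let $z\in U$ be the image of $z_0$. By Lemma \ref{continuity}, we may shrink $U$ so that $|2|^N<2$ and \eqref{small} hold, and so that
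\begin{equation}\label{invertible}
\|\tau h\delta_g-1\|<1/2\quad\text{on $\tau C^0$}
\end{equation}
at every point of $U$.

\begin{prop}\label{family}
After shrinking $U$ around $z$, the subspaces defined by the $g_I$ glue to a proper flat space $Y\to U$, whose $L$-fibre at $z_0$ is $Y_0$.
\end{prop}

\begin{proof}
Choose $r<r'<r''$ close to $r$. By Proposition \ref{flat}, the $g_I$ define flat closed subspaces $Y_I\subset U\times\prod_{i\in I}D(r_i'')$. The equations $\Theta$ give projections $Y_I\to Y_{I'}$ for $I'\subset I$. On the $L$-fibre, these are the inclusions between the intersections of the charts of $Y_0$.

Apply Corollary \ref{flatcor}(2) and (3) along the compact closed polydiscs of polyradius $r'$ over $z$. After shrinking $U$ and restricting to the open polydiscs of polyradius $r'$, the maps $Y_{ij}\to Y_i$ become open immersions. Also, the closed immersions $Y_{ijk}\to Y_{ij}\times_{Y_j}Y_{jk}$ become isomorphisms. So the $Y_i$ glue to a flat space $Y$ over $U$. It is separated because $Y_{ij}$ is closed in $Y_i\times_UY_j$.

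Over $z$, each point of the closed polydisc of polyradius $r_i'$ in the original $Y_i$ is identified with a point of some $\{|x_j|<r_j^-\}$. By compactness, this remains true over a neighbourhood of $z$. There $Y$ is the union of the sets $\{|x_j|\leq r_j^-\}$, so it is proper.
\end{proof}

\begin{prop}\label{versal}
The morphism $U\to\cM$ is smooth.
\end{prop}

\begin{proof}
Its base changes are representable, so we may use Lemma \ref{jacobian}. Let $T_0\subset T_1$ be an extension of germs at a point $t$, possibly archimedean, by an ideal $J$ of square zero. Suppose that we have $Y'\in\cM(T_1)$, a morphism $T_0\to U$, and an isomorphism $Y'_{T_0}\simeq Y_{T_0}$. Lift the composite $T_0\to V$ to $T_1$, so that $h$ is defined over $T_1$.

By Theorem \ref{facts}(4), applied to $J\cO_{Y'}$, the coordinates $x_i$ lift to $Y'$ near the closed polydiscs. The lifts are again closed immersions, since $J$ is nilpotent. As $Y'$ is flat, the ideals of its charts and of their intersections are adapted by Proposition \ref{flat}(3). Their standard bases $g'=m+v'$ lift those over $T_0$, and they satisfy $\Theta$ and \eqref{buchberger}. Moreover, $\tau hv'\in J\cdot\tau C^0$ by \eqref{coeff}.

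For $\xi\in J\cdot\tau C^0$, replacing $x_i$ by $x_i-\xi_i$ replaces $v'$ by $v'+\delta_{g'}\xi$, because $J^2=0$. By \eqref{invertible} and Lemma \ref{continuity}, $\tau h\delta_{g'}$ is an $\cO_{T_1,t}$-linear automorphism of $\tau C^0$. So we can choose $\xi$ to make $\tau hv'=0$. The standard bases now define a morphism $T_1\to U$ extending $T_0\to U$. The spaces $Y'$ and $Y_{T_1}$ are glued from the same subspaces of polydiscs. This gives an isomorphism between them which extends the given one.
\end{proof}

\subsection{The Representability Theorem}

\begin{thm}\label{grauert}
The stack $\cM$ is geometric. Every proper space over a non-archimedean field $L$ with countable value group is an $L$-fibre of a proper flat morphism of analytic spaces over $\Z$.
\end{thm}

\begin{proof}
The second statement is Proposition \ref{family}. For the first, take the disjoint union of the archimedean atlas of Section \ref{arch} and of all the families $Y\to U$ above, which form a set up to isomorphism. It is smooth over $\cM$ by Proposition \ref{versal}.

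To see that it is surjective, let $Y'\in\cM(T)$ and let $t\in T$ be non-archimedean. Take $L=\cH(t)$ and $Y_0=Y'_t$. The isomorphism between $Y_0$ and the $L$-fibre of $Y$ gives a point of $U\times_{\cM}T$ over $t$, by Corollary \ref{hom}.
\end{proof}

\subsection{Moduli of Sheaves and Degenerations}

\begin{cor}\label{coh}
Suppose that $X\to S$ is proper and flat. Then, the stack $\mathbf{Coh}(X/S)$ of coherent sheaves flat over the base is geometric. So are the stacks $\mathbf{Bun}_n(X/S)$ of vector bundles of rank $n$, and in particular the Picard stack.
\end{cor}

\begin{proof}
Send a sheaf $F$ on $X_T$ to the trivial square-zero extension $X_T[F]$. This defines a morphism $\mathbf{Coh}(X/S)\to\cM\times S$. Its fibre over $Y\to T\to S$ parametrises pairs $p:Y\to X_T$ and $i:X_T\to Y$ such that $pi=\mathrm{id}$ and the ideal of $i$ has square zero. The formation of this ideal commutes with base change, since $X$ is flat. So the fibre is representable by Corollaries \ref{hom} and \ref{flatcor}(4). A stack which is representable over a geometric stack is geometric. Finally, $\mathbf{Bun}_n(X/S)$ is an open substack, by properness and Corollary \ref{flatcor}(2) applied to local surjections $\cO^n\to F$.
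\end{proof}

\begin{cor}\label{limit}
Suppose that $L$ is a non-archimedean field of residue characteristic zero with countable value group. Then, every proper space over $L$ is an $L$-fibre of a proper flat family $Y\to U$ over $\Z$, at a point which is a limit of archimedean points of $U$.
\end{cor}

\begin{proof}
The point given by Theorem \ref{grauert} lies over the trivial absolute value of $\mathbb{Q}$, where the local ring of the base is a field. By the local normalisation theorem \cite[Chapter 6]{LP}, an irreducible component of the germ of $U$ at this point has a finite open morphism to an open subset of some $\A^n$ over $\Z$. Affine spaces are open over the spectrum of $\Z$. Hence every neighbourhood of the point contains archimedean points.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Art} M. Artin, \emph{Versal deformations and algebraic stacks}, Invent. Math. 27 (1974).
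\bibitem{BKK} O. Ben-Bassat, J. Kelly and K. Kremnizer, \emph{A perspective on the foundations of derived analytic geometry}, arXiv preprint, 2024.
\bibitem{Bgr} D. Berger, \emph{Espaces de Berkovich sur $\Z$: morphismes \'etales}, arXiv:2112.02907.
\bibitem{Ber} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
\bibitem{Bin} J. Bingener, \emph{Offenheit der Versalit\"at in der analytischen Geometrie}, Math. Z. 173 (1980).
\bibitem{CVV} X. Caruso, T. Vaccon and T. Verron, \emph{Gr\"obner bases over Tate algebras}, Proc. ISSAC 2019.
\bibitem{Con} B. Conrad, \emph{Relative ampleness in rigid geometry}, Ann. Inst. Fourier 56 (2006).
\bibitem{Dou66} A. Douady, \emph{Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier 16 (1966).
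\bibitem{Dou74} A. Douady, \emph{Le probl\`eme des modules locaux pour les espaces $\mathbb{C}$-analytiques compacts}, Ann. Sci. \'Ec. Norm. Sup\'er. 7 (1974).
\bibitem{FK} O. Forster and K. Knorr, \emph{Konstruktion verseller Familien kompakter komplexer R\"aume}, Lecture Notes in Math. 705, Springer, 1979.
\bibitem{Gal} A. Galligo, \emph{Th\'eor\`eme de division et stabilit\'e en g\'eom\'etrie analytique locale}, Ann. Inst. Fourier 29 (1979).
\bibitem{Gra} H. Grauert, \emph{Der Satz von Kuranishi f\"ur kompakte komplexe R\"aume}, Invent. Math. 25 (1974).
\bibitem{HL} U. Hartl and W. L\"utkebohmert, \emph{On rigid-analytic Picard varieties}, J. Reine Angew. Math. 528 (2000).
\bibitem{LP} T. Lemanissier and J. Poineau, \emph{Espaces de Berkovich globaux: cat\'egorie, topologie, cohomologie}, arXiv:2010.08858.
\bibitem{Mik} Y. Mikami, \emph{Geometric properties of the analytic Emerton--Gee stack}, arXiv:2610.38115.
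\bibitem{Pal} V. Palamodov, \emph{Deformations of complex spaces}, Russian Math. Surveys 31 (1976).
\bibitem{Poi10} J. Poineau, \emph{La droite de Berkovich sur $\Z$}, Ast\'erisque 334 (2010).
\bibitem{Poi13} J. Poineau, \emph{Espaces de Berkovich sur $\Z$: \'etude locale}, Invent. Math. 194 (2013).
\bibitem{PY} M. Porta and T. Y. Yu, \emph{Representability theorem in derived analytic geometry}, J. Eur. Math. Soc. 22 (2020).
\bibitem{Pou} G. Pourcin, \emph{Th\'eor\`eme de Douady au-dessus de $S$}, Ann. Scuola Norm. Sup. Pisa 23 (1969).
\bibitem{Sav} R. Savage, \emph{A representability theorem for stacks in derived geometry contexts}, arXiv preprint, 2024.
\bibitem{Wan} Q. Wang, \emph{The relative GAGA theorem and an application to the analytic mapping stacks}, arXiv:2601.12299.
\end{thebibliography}

\end{document}
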